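# Yang–Mills fields, instanton bubbles, and prescribed singular sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in every energy supercritical dimension $n\ge5$ the hyperbolic Yang–Mills equation has solutions with smooth, compactly supported data that blow up exactly on a prescribed compact set. This set can be any non-empty compact subset of $\mathbf R^{n-5}$, and it can have any Hausdorff dimension less than $n-4$. At each singular point an instanton bubbles off, and the curvature grows faster than every power of the inverse remaining time.

## 1 Introduction

Consider an $\mathrm{SU}(2)$–connection $A$ on Minkowski space $\mathbf R^{1+n}$. It is a *Yang–Mills field* if
$$\mathrm d_A^*F_A=0. \tag{1.1}$$
Suppose that $A$ has smooth, compactly supported Cauchy data at time $-T$ and ceases to be smooth at time $0$. Its *singular set* consists of those $p\in\mathbf R^n$ for which $A$ does not extend smoothly, in any gauge, to a neighbourhood of $(0,p)$ in $\{t\le0\}$.

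Which sets can be singular sets, and how does the curvature behave near them? The following is known.

- For $n=3$ there is no blow-up, by work of Eardley and Moncrief [EM82].
- In the energy critical dimension $n=4$, Krieger, Schlag and Tataru [KST09] and Raphaël and Rodnianski [RR12] constructed solutions in which an instanton collapses to a point. Oh and Tataru [OT21] proved that finite time blow-up in this dimension always involves bubbling.
- For $n\ge5$ there are self-similar solutions, found by Cazenave, Shatah and Tahvildar-Zadeh [CST98], Bizoń [Biz02], and Bizoń and Biernat [BB15]. They blow up at one point with $|F_A|\approx|t|^{-2}$. Their stability is studied in [Don14, Glo22, DO23].

Finite speed of propagation allows one to place finitely many of these solutions side by side. One can also add dummy variables and cut off, in which case the singular set contains an open piece of an affine subspace. To our knowledge, no other singular sets have been constructed for $n\ge5$. Nor do we know of an earlier example in these dimensions of an isolated singularity of *type II*, meaning that $t^2|F_A|$ is unbounded.

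For the focusing semilinear wave equation, Cazenave, Martel and Zhao [CMZ20] showed that any compact set is a singular set. They rely on ODE blow-up, for which (1.1) has no known counterpart; see the discussion in Kadar–Li [KL26]. In this article we prescribe the singular set of (1.1) by a different mechanism.

**Definition 1.2.** A set $K_1\subset\mathbf R$ is *porous* if there is an $\eta>0$ such that every interval $I$ contains an interval of length $\eta|I|$ disjoint from $K_1$.

Set $m:=n-4$, write $\mathbf R^n=\mathbf R^m\times\mathbf R^4$, and identify $\mathbf R^m$ with $\mathbf R^m\times\{0\}$.

**Theorem 1.3.** *Let $n\ge5$. Let $K\subset\mathbf R^m$ be a non-empty compact set whose projection $K_1$ to the last coordinate axis is porous. Then there are constants $T,c>0$ and a smooth Yang–Mills field $A$ on*
$$([-T,0]\times\mathbf R^n)\setminus(\{0\}\times K),$$
*vanishing outside a bounded set, with the following properties.*

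1. *For all $p\in K$ and $t\in[-T,0)$,*
$$\exp(|t|^{-1/3}/c)\le|F_A(t,p)|\le\|F_A(t)\|_{L^\infty}\le\exp(c|t|^{-1/3}).$$
*In particular, the singular set of $A$ is $K$.*
2. *For every $p\in K$, suitable rescalings of $A$ about $(t,p)$ converge in $C^\infty_{\rm loc}$, as $t\to0$, to the pullback of the charge one instanton on $\mathbf R^4$.*
3. *The integrals $\int_{\{x\}\times\mathbf R^4}|F_A(t)|^2$ are bounded uniformly in $x\in\mathbf R^m$ and $t<0$, and $F_A(t)$ converges in $L^2(\mathbf R^n)$ as $t\to0$.*
4. *If $K_1=\{0\}$, then $A$ extends to a smooth Yang–Mills field on $([-T,T]\times\mathbf R^n)\setminus(\{0\}\times K)$.*

A point is porous, and so are the standard self-similar Cantor sets, which realise every dimension in $(0,1)$. Taking products of such Cantor sets with cubes gives the second part of the next statement.

**Corollary 1.4.** *In every dimension $n\ge5$, solutions of (1.1) with smooth, compactly supported data realise:*

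- *every non-empty compact subset of $\mathbf R^{n-5}$ as their singular set;*
- *every number in $[0,n-4)$ as the Hausdorff dimension of their singular set;*
- *type II blow-up at a single point, with a smooth continuation to later times.*

The proof places an instanton of size $\lambda(t,x)$ in each fibre $\{(t,x)\}\times\mathbf R^4$. To leading order, (1.1) requires $\lambda$ to solve the linear wave equation. We choose a solution that is positive for $t<0$ and vanishes to infinite order exactly on $\{0\}\times K$. Near this set the instantons are much smaller than the length over which their size varies. Hence the approximation improves as one approaches the singularity.

*Remark 1.5.* Theorem 1.3 does not characterise singular sets. The set $K$ lies in a plane of codimension four, and it has measure zero in that plane. The data are very special, and we claim no stability.

*Remark 1.6.* Several of the techniques have precedents.

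- The slow motion of solitons along their moduli space goes back to Manton [Man82].
- Gluing instantons along a submanifold of codimension four, with their moduli constrained by an equation on the submanifold, appears in the elliptic work of Brendle [Bre03] and Walpuski [Wal17]. So does the fibrewise splitting into zero modes and a remainder.
- Del Pino, Jerrard and Musso [dPJM20] combined high order approximations with energy estimates for interfaces in wave equations.
- Solving away from the singular time, starting from a very accurate approximate solution, follows Merle [Mer90] and [KST09].
- Collot, Merle and Raphaël [CMR20] used a lower-dimensional bubble to produce an isolated type II singularity of a heat equation.

Type II blow-up at a point for other supercritical wave equations was obtained in large dimensions by Collot [Col18] and by Ghoul, Ibrahim and Nguyen [GIN18].

## 2 Review of equivariant Yang–Mills fields

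Since (1.1) is invariant under time reversal, we work on $\{t\ge0\}$ from now on.

**Convention 2.1.** We write $a\lesssim b$ if $a\le cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. The constant $c$ may depend on $n$, $K$ and indices such as $\alpha,k,\kappa,N$. It never depends on the point, or on the times $\delta$ and $T$ introduced later.

The symbol $\partial$ denotes derivatives in $(t,x)\in\mathbf R^{1+m}$, $\nabla$ is the gradient in $x$, and $\Box:=\partial_t^2-\Delta_x$. A function on $\{t\ge0\}$ is *even* if its $t$–derivatives of odd order vanish at $t=0$. We fix a smooth $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

### 2.1 Reduction to a scalar equation

Identify $\mathbf R^4$ with the quaternions, with coordinate $y$ and $r:=|y|$. For a smooth function $v$ of $(t,x,r^2)$ set
$$A:=\tfrac12v\,\mathrm{Im}(\bar y\,\mathrm dy). \tag{2.2}$$
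These are exactly the connections invariant under $y\mapsto q_1yq_2^{-1}$, for unit quaternions $q_1,q_2$, combined with conjugation by $q_2$. Hence $\mathrm d_A^*F_A$ has the same form, and (1.1) is the Euler–Lagrange equation of the restricted action.

In terms of $u:=1-r^2v$, the restricted action is a multiple of
$$\int\Big(-u_t^2+|\nabla u|^2+u_r^2+\frac{(1-u^2)^2}{r^2}\Big)\,r\,\mathrm dr\,\mathrm dx\,\mathrm dt.$$
We regard $v$ as a radial function of $z\in\mathbf R^6$ with $|z|=r$. Then (1.1) becomes
$$(\Box-\Delta_z)v=6v^2-2r^2v^3. \tag{2.3}$$
Moreover,
$$|F_A|\approx r^{-1}(|\partial u|+|u_r|)+r^{-2}|1-u^2|, \tag{2.4}$$
and $|F_A|\approx|v|$ at $r=0$.

### 2.2 The free wave equation

In $D$ space dimensions, the Kirchhoff–Poisson formulae [Eva10, §2.4] write the free wave with data $(f,0)$ as
$$w(t,x)=\sum_{k=0}^Dt^k\int_{|\omega|\le1}\langle\nabla^kf(x+t\omega),\mathrm d\nu_k(\omega)\rangle. \tag{2.5}$$
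Here the $\nu_k$ are finite tensor-valued measures and $\nu_0$ is a probability measure. For data $(0,f)$ the solution is $t$ times an expression of the same kind.

For $\xi=(t,x)$ set $J(\xi):=\{(t',x'):t'\ge0,\ |x'-x|\le t-t'\}$. By Duhamel's principle, the solution $w$ with source $f$ and zero data satisfies, for $t\le1$,
$$|\partial^\alpha w(\xi)|\lesssim\max_{|\beta|\le|\alpha|+D}\ \sup_{J(\xi)}|\partial^\beta f|. \tag{2.6}$$

## 3 The instanton and its zero mode

The charge one instanton of size $\lambda>0$ corresponds to the static solution $V_\lambda$ of (2.3) given below. We also record its derivative in $\lambda$ and the linearisation at it:
$$V_\lambda:=\frac2{\lambda^2+r^2},\qquad\zeta_\lambda:=\partial_\lambda V_\lambda=\frac{-4\lambda}{(\lambda^2+r^2)^2},$$
$$L_\lambda:=-\Delta_z+U_\lambda,\qquad U_\lambda:=\frac{-24\lambda^2}{(\lambda^2+r^2)^2}.$$
Throughout, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mathbf R^6)$. Since $\zeta_\lambda(z)=\lambda^{-3}\zeta_1(z/\lambda)$, the number $\mathfrak m:=\|\zeta_\lambda\|^2$ is independent of $\lambda$. Thus
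$$L_\lambda\zeta_\lambda=0\quad\text{and}\quad\langle\partial_\lambda\zeta_\lambda,\zeta_\lambda\rangle=0. \tag{3.1}$$

Now let $\lambda$ be a positive function of $(t,x)$. Then $v=V_\lambda+b$ solves (2.3) if and only if
$$e(\lambda,b):=\Box V_\lambda+(\Box+L_\lambda)b-6(1-r^2V_\lambda)b^2+2r^2b^3 \tag{3.2}$$
vanishes. By (3.1),
$$\Box V_\lambda=(\Box\lambda)\zeta_\lambda+(\lambda_t^2-|\nabla\lambda|^2)\,\partial_\lambda\zeta_\lambda\quad\text{and}\quad\langle\Box V_\lambda,\zeta_\lambda\rangle=\mathfrak m\,\Box\lambda. \tag{3.3}$$
This is the origin of the wave equation for $\lambda$.

Fix $Z\in C_c^\infty(\mathbf R^6)$ with $\langle Z,\zeta_1\rangle=1$, and set $Z_\lambda(z):=\lambda^{-3}Z(z/\lambda)$.

**Proposition 3.4.** *If $h\in H^1(\mathbf R^6)$, not necessarily radial, satisfies $\langle h,Z_\lambda\rangle=0$, then*
$$\|h/r\|^2\lesssim\|\nabla_zh\|^2\lesssim\langle L_\lambda h,h\rangle.$$

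*Proof.* The first inequality is Hardy's. For the second we may assume $\lambda=1$ by scaling.

As $\zeta_1$ has no zeros, $\langle L_1h,h\rangle=\int\zeta_1^2|\nabla_z(h/\zeta_1)|^2$ for $h\in C_c^\infty$. By density, the quadratic form is non-negative on $\dot H^1$ and vanishes only on multiples of $\zeta_1$.

Suppose that $\|\nabla_zh_i\|=1$, $\langle h_i,Z\rangle=0$ and $\langle L_1h_i,h_i\rangle\to0$. Pass to a weak limit $h$ in $\dot H^1$. Since $U_1=O(r^{-4})$, the inequalities of Hardy and Rellich give $\int U_1h^2=\lim\int U_1h_i^2=-1$. Hence $h\neq0$ and $\langle L_1h,h\rangle\le0$. So $h$ is a non-zero multiple of $\zeta_1$, contradicting $\langle h,Z\rangle=0$. ∎

## 4 The scale function

We regard $K$ as a subset of a torus $\mathbf T:=\mathbf R^m/\ell\mathbf Z^m$ with $\ell\ge\operatorname{diam}K+10$. Let $d(x)$ be the distance from $x$ to $K$, and $d_1(x_m)$ the distance from $x_m$ to $K_1$. Set
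$$\sigma:=t+\theta(d_1+d^3)\quad\text{and}\quad\Lambda:=\sigma^{-4/3},$$
with $\theta>0$ so small that $|\nabla\sigma|\le1/8$. The zero set of $\sigma$ is $\{0\}\times K$.

**Proposition 4.1.** *There are $T_0\in(0,1]$ and a smooth solution $\lambda_0$ of $\Box\lambda_0=0$ on $[0,T_0]\times\mathbf T$ such that on $B:=([0,T_0]\times\mathbf T)\setminus(\{0\}\times K)$:*

1. *$0<\lambda_0\le1/2$ and $\log(1/\lambda_0)\approx\sigma^{-1/3}$;*
2. *$|\partial^\alpha\lambda_0|\lesssim\Lambda^{|\alpha|}\lambda_0$ for all $\alpha$;*
3. *$\lambda_0(\xi')\lesssim\lambda_0(\xi)^{1-\kappa}$ for all $\kappa\in(0,1)$ and $\xi'\in J(\xi)$.*

*If $K_1=\{0\}$, then $\lambda_0$ is even.*

*Proof.* We use regularised distances [Ste70, Chapter VI, Theorem 2]. This is a function $\tilde d\approx d$, smooth off $K$, with $|\nabla^k\tilde d|\lesssim d^{1-k}$, and likewise $\tilde d_1$. If $K_1=\{0\}$, we take $\tilde d_1:=|\sin(\pi x_m/\ell)|$.

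We also use an elementary fact. Given $k,c,C>0$, there is an $\eta>0$ such that
$$a^{-k}\exp(-a^{-1/3}/c)\lesssim\exp(-Cs^{-1/3})\qquad\text{for }0<a\le\eta s. \tag{4.2}$$

**Step 1.** *A positive wave depending only on $(t,x_m)$.*

Set $f_1:=\exp(-\tilde d_1^{-1/3})$ and $I:=[x_m-t,x_m+t]$. Define
$$\lambda_1:=\tfrac12\big(f_1(x_m+t)+f_1(x_m-t)\big)+\tfrac\varepsilon2\int_If_1,$$
where $\varepsilon=0$ if $K_1=\{0\}$ and $\varepsilon=1$ otherwise. Then $\Box\lambda_1=0$.

Put $\sigma_1:=t+d_1(x_m)$ and $G:=\max_If_1$. Porosity gives $\max_Id_1\approx\sigma_1$. Therefore $\log(1/G)\approx\sigma_1^{-1/3}$, and $d_1\approx\sigma_1$ at a point $a_*\in I$ where $f_1=G$.

We claim that
$$\sigma_1^{4/3}G\lesssim\lambda_1\lesssim G. \tag{4.3}$$
The upper bound is clear. Since $|(\log f_1)'|\lesssim d_1^{-4/3}$, we have $f_1\approx G$ on an interval about $a_*$ of radius comparable to $\sigma_1^{4/3}$. If this interval contains an endpoint of $I$, then $\lambda_1\gtrsim G$. Otherwise it lies in $I$, and for $\varepsilon=1$ the integral gives the lower bound. For $\varepsilon=0$, either $G$ is attained at an endpoint of $I$, or $I$ contains $\ell/2$ and $f_1\approx1$ on $I$. This proves (4.3).

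Next,
$$|\partial^\alpha\lambda_1|\lesssim\sigma_1^{-4|\alpha|/3}\lambda_1. \tag{4.4}$$
Indeed, for $\alpha\neq0$ the left-hand side is bounded by the values of $d_1^{-4|\alpha|/3}f_1$ at the endpoints of $I$. At an endpoint with $d_1\ge\eta\sigma_1$ we use $f_1\le2\lambda_1$. At an endpoint with $d_1\le\eta\sigma_1$ we use (4.2) and (4.3).

**Step 2.** *A wave that detects $K$.*

Let $\lambda_2$ be the free wave with data $(f_2,0)$, where $f_2:=\exp(-1/\tilde d)$. It need not be positive. We have $|\nabla^kf_2|\lesssim d^{-2k}f_2$. Fix a small $\eta_0>0$.

If $t\le\eta_0d(x)^2$, then $f_2\approx f_2(x)$ on the ball $B_t(x)$. The terms with $k\ge1$ in (2.5) are $O(\eta_0f_2(x))$. Hence
$$\lambda_2\approx f_2(x)\quad\text{and}\quad|\partial^\alpha\lambda_2|\lesssim d^{-2|\alpha|}f_2(x).$$

If $t\ge\eta_0d(x)^2$, then $d\lesssim t^{1/2}$ on $B_t(x)$. By (2.5), both $\sup_{B_t(x)}f_2$ and $|\partial^\alpha\lambda_2|$ are $\lesssim\exp(-t^{-1/2}/c)$. On the other hand, $\lambda_1\gtrsim\exp(-ct^{-1/3})$. So for $t\le T_0$, with $T_0$ small,
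$$|\lambda_2|\le\tfrac12\lambda_1\quad\text{and}\quad\sup_{B_t(x)}f_2+|\partial^\alpha\lambda_2|\lesssim\lambda_1.$$

**Step 3.** *Conclusion.*

Let $\lambda_0$ be a small positive multiple of $\lambda_1+\lambda_2$. By Step 2, $\lambda_0\approx\lambda_1+f_2$. Since $\sigma\approx\sigma_1+d^3$, this proves (1).

For (2), it remains to bound $\sigma_1^{-4k/3}\lambda_1$ and $d^{-2k}f_2$ by a multiple of $\Lambda^k\lambda_0$. This is immediate if $\sigma_1\ge\eta\sigma$, respectively $d^3\ge\eta\sigma$. Otherwise it follows from (4.2) and (1).

For (3), let $\xi'=(t',x')\in J(\xi)$. Step 2 gives $f_2(x')\lesssim\lambda_0(\xi)$. By (4.3),
$$\lambda_1(\xi')\lesssim G(\xi')\le G(\xi)\lesssim\sigma_1^{-4/3}\lambda_1(\xi)\lesssim\lambda_1(\xi)^{1-\kappa}.$$

Finally, $\lambda_2$ is even, and so is $\lambda_1$ if $\varepsilon=0$. ∎

## 5 Weighted spaces

By Proposition 4.1(1), every power of $\Lambda$ is $\lesssim\lambda_0^{-\kappa}$ for every $\kappa>0$. We build this loss into the definitions. Set $s:=r^2$ and $\rho:=(\lambda_0^2+r^2)^{1/2}$.

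**Definition 5.1.** The space $\mathcal O^p$ consists of the smooth functions $f$ on $B$ with $|\partial^\alpha f|\lesssim\lambda_0^{p-\kappa}$ for all $\alpha$ and all $\kappa>0$.

The space $\mathcal S^{p,q}$ consists of the smooth functions $f$ on $B\times\mathbf R^6$, radial in $z$, such that for all $\alpha$, $k$ and $\kappa>0$,
$$|\partial^\alpha\partial_s^kf|\lesssim\lambda_0^{p-\kappa}\rho^{q-2k}\ \text{ on }\{r\le2\},\qquad|\partial^\alpha\partial_r^kf|\lesssim\lambda_0^{p-\kappa}r^{-4}\ \text{ on }\{r\ge1\}.$$
These are Fréchet spaces. An index $\infty$ denotes the intersection over all values of that index.

We call $\lambda$ *admissible* if $\lambda-\lambda_0\in\mathcal O^3$ and $|\lambda-\lambda_0|\le\lambda_0/2$. An admissible $\lambda$ satisfies $|\partial^\alpha\lambda|\lesssim\Lambda^{|\alpha|}\lambda$.

**Proposition 5.2.**

1. *$\mathcal S^{p,q}\subset\mathcal S^{p,q-1}\cap\mathcal S^{p-1,q+1}$. The operator $\partial$ preserves $\mathcal S^{p,q}$, and $\Delta_z$ maps it to $\mathcal S^{p,q-2}$.*
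2. *If $f\in\mathcal S^{p,q}$ and $f'\in\mathcal S^{p',q'}$, then*
$$ff'\in\mathcal S^{p+p',q+q'},\qquad r^2ff'\in\mathcal S^{p+p',q+q'+2},\qquad\langle f,f'\rangle\in\mathcal O^{p+p'+\min\{0,q+q'+6\}}.$$
3. *Let $\lambda$ be admissible and $j\ge0$. Then $\partial_\lambda^j\zeta_\lambda\in\mathcal S^{1-j,-4}$ and $\partial_\lambda^jU_\lambda\in\mathcal S^{2-j,-4}$. Multiplication by $r^2V_\lambda$ preserves $\mathcal S^{p,q}$.*

*Proof.* Use $\lambda_0\le\rho$, the identity $\Delta_z=4s\partial_s^2+12\partial_s$, and the formulae of Section 3. A logarithm arises in (2) if $q+q'=-6$, and it is absorbed by $\lambda_0^{-\kappa}$. ∎

**Proposition 5.3.** *Let $p>0$, and impose zero Cauchy data at $t=0$.*

1. *If $f\in\mathcal O^p$, then the solution of $\Box\mu=f$ lies in $\mathcal O^p$.*
2. *If $f\in\mathcal S^{p,\infty}$, then the solution of $(\Box-\Delta_z)w=f$ lies in $\mathcal S^{p,0}$.*

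*Proof.* In both cases $f$ extends smoothly by zero over $\{0\}\times K$. Part (1) follows from (2.6) and Proposition 4.1(3).

In (2), all Cartesian derivatives of $f$ are $\lesssim\lambda_0^{p-\kappa}(1+r)^{-4}$. By (2.6) with $D=m+6$, the same holds for $w$. Finally, $w$ is radial, so on $\{r\le2\}$ the derivative $\partial_s^kw$ is bounded by Cartesian derivatives of order at most $2k$. ∎

**Proposition 5.4.**

1. *If $f_j\in\mathcal S^{p,q+2j}$ for $j\ge0$, then there is an $f$ with $f-\sum_{j<k}f_j\in\mathcal S^{p,q+2k}$ for all $k\ge0$.*
2. *If $f\in\mathcal S^{p,q}$, then $f-\chi(\lambda_0/\epsilon)f\in\mathcal S^{\infty,q}$, and $\chi(\lambda_0/\epsilon)f\to0$ in $\mathcal S^{p-1,q}$ as $\epsilon\to0$. The same holds for $\mathcal O^p$.*

*Proof.* Multiplication by $\chi(\lambda_0/\epsilon)$ or by $\chi(\rho/\epsilon)$ is bounded on these spaces, uniformly in $\epsilon\le1/2$. This gives (2).

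It also shows that $\chi(\rho/\epsilon)f_j$ tends to zero in $\mathcal S^{p,q+2j-1}$, while it differs from $f_j$ by an element of $\mathcal S^{p,\infty}$. As in Borel's lemma, $f:=\sum_j\chi(\rho/\epsilon_j)f_j$ satisfies (1) if $\epsilon_j\to0$ fast enough. ∎

## 6 Pregluing construction

The aim of this section is to solve (2.3) to infinite order.

**Proposition 6.1.** *There are an admissible $\lambda$ and a function $b\in\mathcal S^{2,-2}$ such that*
$$e(\lambda,b)\in\mathcal S^{\infty,-4}\quad\text{and}\quad|b|\lesssim\Lambda^2.$$
*If $\lambda_0$ is even, then so are $\lambda$ and $b$.*

We first invert the linear part. Fix an admissible $\lambda$, and drop it from the notation. For a radial function $f$, variation of constants gives the radial solution of $Lw=f$ that vanishes at $r=0$:
$$L^{-1}f=-\tfrac14s\,\zeta\,M_0\big(\zeta^{-2}M_2(f\zeta)\big),\qquad(M_jF)(s):=\int_0^1F(\tau s)\,\tau^j\,\mathrm d\tau.$$
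Set $Rf:=\chi(r)L^{-1}f$.

**Proposition 6.2.** *Let $f\in\mathcal S^{p,q}$. Suppose that $q\ge-2$, or that $q=-4$ and $\langle f,\zeta\rangle=0$. Then $Rf\in\mathcal S^{p,q+2}$ and $LRf-f\in\mathcal S^{p,\infty}$.*

*Proof.* We work on $\{r\le2\}$. The operator $M_j$ commutes with $\partial$, and $\partial_s^kM_j=M_{j+k}\partial_s^k$. Using $\tau\rho^2\le\lambda_0^2+\tau s\le\rho^2$, one finds for $q'\ge-2j-2$ that
$$\int_0^1\tau^{j+k}(\lambda_0^2+\tau s)^{q'/2-k}\,\mathrm d\tau\lesssim\rho^{q'-2k}\log(2\rho/\lambda_0).$$
So $M_j$ preserves $\mathcal S^{p',q'}$ in this range. If $q\ge-2$, it follows that $M_2(f\zeta)\in\mathcal S^{p+1,q-4}$.

The same conclusion holds in the second case. On $\{r\le\lambda_0\}$ it is immediate. On $\{r\ge\lambda_0\}$ it follows from the orthogonality, which gives
$$M_2(f\zeta)(s)=-s^{-3}\int_s^\infty(f\zeta)(s')\,s'^2\,\mathrm ds'.$$

Hence $\zeta^{-2}M_2(f\zeta)\in\mathcal S^{p-1,q+4}$, a space preserved by $M_0$. This shows that $Rf\in\mathcal S^{p,q+2}$. Finally, $LRf-f$ is supported in $\{r\ge1\}$. ∎

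**Proposition 6.3.** *Let $p>0$ and $f\in\mathcal S^{p,-4}$ with $\langle f,\zeta\rangle=0$. Then there is a $b'\in Rf+\mathcal S^{p,0}\subset\mathcal S^{p,-2}$ with*
$$(\Box+L)b'-f\in\mathcal S^{p+2,-4}.$$

*Proof.* Set $b_0:=Rf$ and $b_{j+1}:=-R\Box b_j$. By Proposition 6.2, $b_j\in\mathcal S^{p,2j-2}$ and
$$(\Box+L)\sum_{j\le k}b_j-f\in\Box b_k+\mathcal S^{p,\infty}.$$
Let $b_*$ be an asymptotic sum of the $b_j$, as in Proposition 5.4(1). Then $f_*:=(\Box+L)b_*-f\in\mathcal S^{p,\infty}$.

By Proposition 5.3 there is a $w\in\mathcal S^{p,0}$ with $(\Box-\Delta_z)w=-f_*$. For $b':=b_*+w$ the remaining error is $Uw\in\mathcal S^{p+2,-4}$. ∎

*Proof of Proposition 6.1.*

**Step 1.** *The effect of changing $b$ and $\lambda$.*

Let $\lambda$ be admissible and $b\in\mathcal S^{2,-2}$. If $b'\in\mathcal S^{p,-2}$ with $p\ge2$, then (3.2) and Proposition 5.2 give
$$e(\lambda,b+b')-e(\lambda,b)\in(\Box+L_\lambda)b'+\mathcal S^{p+2,-4}\subset\mathcal S^{p,-4}. \tag{6.4}$$

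Now let $\mu\in\mathcal O^{p-1}$ with $p\ge4$, and suppose that $\lambda+\mu$ is admissible. Passing from $\lambda$ to $\lambda+\mu$ changes $V$ and $U$ by elements of $\mathcal S^{p,-4}$, and $\zeta$ by an element of $\mathcal S^{p-1,-4}$. Hence
$$e(\lambda+\mu,b)-e(\lambda,b)\in\mathcal S^{p,-4}. \tag{6.5}$$

Set $\pi(\lambda,b):=\langle e(\lambda,b),\zeta_\lambda\rangle$. By (3.1) and (3.3),
$$\pi(\lambda,b)=\mathfrak m\,\Box\lambda+\big\langle\Box b-6(1-r^2V_\lambda)b^2+2r^2b^3,\ \zeta_\lambda\big\rangle.$$
The first entry of the bracket lies in $\mathcal S^{2,-2}$, and it changes by an element of $\mathcal S^{p+4,-6}$. So Proposition 5.2(2) gives
$$\pi(\lambda+\mu,b)-\pi(\lambda,b)-\mathfrak m\,\Box\mu\in\mathcal O^{p+1}. \tag{6.6}$$

**Step 2.** *The first correction.*

By (3.3), $e(\lambda_0,0)=\Box V_{\lambda_0}$ lies in $\mathcal S^{2,-4}$ and is orthogonal to $\zeta_{\lambda_0}$. Proposition 6.3 and (6.4) yield
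$$b_{(2)}\in-R\,\Box V_{\lambda_0}+\mathcal S^{2,0}\quad\text{with}\quad e(\lambda_0,b_{(2)})\in\mathcal S^{4,-4}.$$
By scaling,
$$R\,\Box V_{\lambda_0}=\chi(r)\,\frac{(\partial_t\lambda_0)^2-|\nabla\lambda_0|^2}{\lambda_0^2}\,\Phi(r/\lambda_0),\qquad\Phi:=L_1^{-1}\big(\partial_\lambda\zeta_\lambda|_{\lambda=1}\big).$$
The orthogonality in (3.1) and the formula for $L^{-1}$ show that $\Phi=O((1+r)^{-2})$. Elements of $\mathcal S^{2,0}$ are bounded. Hence $|b_{(2)}|\lesssim\Lambda^2$.

**Step 3.** *Induction.*

Suppose that $e(\lambda,b)\in\mathcal S^{p,-4}$ for some even $p\ge4$. Then $\pi(\lambda,b)\in\mathcal O^{p-1}$. Solve $\mathfrak m\,\Box\mu=-\pi(\lambda,b)$ by Proposition 5.3, and set $\mu_{(p)}:=\chi(\lambda_0/\epsilon_p)\mu$. For $\epsilon_p$ small we have $|\mu_{(p)}|\le2^{-p}\lambda_0$, so admissibility is preserved throughout the induction.

Put $\lambda':=\lambda+\mu_{(p)}$. By (6.5), (6.6) and Proposition 5.4(2),
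$$e(\lambda',b)\in\mathcal S^{p,-4}\quad\text{and}\quad\pi(\lambda',b)\in\mathcal O^{p+1}.$$
The component of $e(\lambda',b)$ along $\zeta_{\lambda'}$ therefore lies in $\mathcal S^{p+2,-4}$.

Apply Proposition 6.3 to the negative of the remaining part, and multiply the result by $\chi(\lambda_0/\epsilon'_p)$. This gives $b_{(p)}\in\mathcal S^{p,-2}$ with
$$e(\lambda',b+b_{(p)})\in\mathcal S^{p+2,-4}.$$

By Proposition 5.4(2), we can choose $\epsilon_p$ and $\epsilon_p'$ so that the first $p$ seminorms of $\mu_{(p)}$ in each $\mathcal O^j$, $3\le j\le p-2$, and of $b_{(p)}$ in each $\mathcal S^{j,-2}$, $2\le j\le p-1$, are at most $2^{-p}$.

**Step 4.** *Summation.*

Set $\lambda:=\lambda_0+\sum_{p\ge4}\mu_{(p)}$ and $b:=\sum_{p\ge2}b_{(p)}$. The tails of these series starting at $p$ lie in $\mathcal O^{p-1}$ and $\mathcal S^{p,-2}$ respectively. By (6.4) and (6.5), $e(\lambda,b)\in\mathcal S^{p,-4}$ for every $p$.

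Since $b-b_{(2)}\in\mathcal S^{4,-2}\subset\mathcal S^{2,0}$, we have $|b|\lesssim\Lambda^2$. Every operation used above preserves evenness. ∎

## 7 Linear estimates

Fix $\lambda$ and $b$ as in Proposition 6.1, and write $e:=e(\lambda,b)$. Then
$$e(\lambda,b+\varphi)=e+P\varphi+Q(\varphi),$$
where
$$P:=\Box+L+W,\qquad W:=-12(1-r^2V)b+6r^2b^2,$$
$$Q(\varphi):=-6(1-r^2V-r^2b)\varphi^2+2r^2\varphi^3.$$
Since $r^2b$ is bounded, $|W|\lesssim\Lambda^2$.

Define weights and norms, at a fixed time $t>0$, by
$$w_N:=\exp(N\sigma^{-1/3}),\qquad\|\varphi\|_{k,N}:=\sum_{|\alpha|\le k}\|w_N\partial_{x,z}^\alpha\varphi\|_{L^2(\mathbf T\times\mathbf R^6)}.$$
By Proposition 4.1(1), there is an $N_\lambda$ with $\lambda^{-1}\lesssim w_{N_\lambda}$.

**Proposition 7.1.** *There is a constant $N_*$, and for each $k\ge0$ a constant $N_k$, with the following property. Let $N\ge N_*$ and $0<\delta<T\le T_0$. Let $\varphi$ be smooth and compactly supported on $[\delta,T]\times\mathbf T\times\mathbf R^6$, with zero Cauchy data at $t=\delta$. Then*
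$$\sup_{[\delta,T]}\big(\|\varphi\|_{k+1,N}+\|\varphi_t\|_{k,N}\big)\lesssim T^{1/2}\sup_{[\delta,T]}\|P\varphi\|_{k,N+N_k}.$$

The difficulty is that $|U_t|$ is as large as $\Lambda\lambda^{-2}$, so the usual energy estimate loses far too much. We remove the contribution of the zero mode by correcting the multiplier, in the manner of Kato's adiabatic theorem [Kat50]. What remains has size $\Lambda$, and this is the logarithmic derivative of the weight.

### 7.1 The modified energy

At each point $(t,x)$, decompose
$$\varphi=\mu\zeta+h,\qquad\mu:=\langle\varphi,Z_\lambda\rangle.$$
Then $\langle h,Z_\lambda\rangle=0$ and $\langle L\varphi,\varphi\rangle=\langle Lh,h\rangle$. By scaling, $\|\partial^\alpha\zeta\|+\|\partial^\alpha Z_\lambda\|\lesssim\Lambda^{|\alpha|}$. Therefore
$$\|\mu\zeta_t\|\lesssim\Lambda\|\varphi\|\quad\text{and}\quad\|\partial(\mu\zeta_t)\|\lesssim\Lambda\|\partial\varphi\|+\Lambda^2\|\varphi\|. \tag{7.2}$$

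Choose a constant $M\ge1$ with $M\Lambda^2\|\varphi\|^2\ge2\|\mu\zeta_t\|^2$. Define
$$\psi:=\varphi_t-\mu\zeta_t,\qquad\mathfrak f:=\langle\nabla\varphi,\psi\rangle,$$
$$\mathfrak e:=\tfrac12\|\partial\varphi\|^2+\tfrac12\langle L\varphi,\varphi\rangle-\langle\varphi_t,\mu\zeta_t\rangle+M\Lambda^2\|\varphi\|^2.$$
The Cauchy–Schwarz inequality gives
$$\mathfrak e\ge\tfrac14\|\partial\varphi\|^2+\tfrac12\langle L\varphi,\varphi\rangle+\tfrac12M\Lambda^2\|\varphi\|^2\quad\text{and}\quad|\mathfrak f|\le4\mathfrak e. \tag{7.3}$$

**Proposition 7.4.** *We have $\ \partial_t\mathfrak e-\operatorname{div}\mathfrak f\le c\Lambda\mathfrak e+\|P\varphi\|^2$.*

*Proof.* Differentiating $L\zeta=0$ gives $L\zeta_t=-U_t\zeta$, and hence $\langle U_t\zeta,\zeta\rangle=0$. Consequently,
$$\langle L\varphi,\psi\rangle=\tfrac12\partial_t\langle L\varphi,\varphi\rangle-\tfrac12\langle U_t\varphi,\varphi\rangle+\mu\langle U_t\zeta,\varphi\rangle=\tfrac12\partial_t\langle L\varphi,\varphi\rangle-\tfrac12\langle U_th,h\rangle.$$
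Since $|U_t|\lesssim\Lambda r^{-2}$, Proposition 3.4 bounds the last term by $c\Lambda\mathfrak e$.

Next,
$$\langle\Box\varphi,\psi\rangle=\partial_t\Big(\tfrac12\|\partial\varphi\|^2-\langle\varphi_t,\mu\zeta_t\rangle\Big)-\operatorname{div}\mathfrak f+\langle\varphi_t,\partial_t(\mu\zeta_t)\rangle-\langle\nabla\varphi,\nabla(\mu\zeta_t)\rangle.$$
By (7.2) and (7.3), the last two terms are bounded by $c\Lambda\mathfrak e$.

The same bound holds for $\langle W\varphi,\psi\rangle$, because $|W|\lesssim\Lambda^2$. As $\Lambda$ decreases in $t$, we also have $\partial_t(\Lambda^2\|\varphi\|^2)\le c\Lambda\mathfrak e$. Finally, $|\langle P\varphi,\psi\rangle|\le\|P\varphi\|^2+c\mathfrak e$ and $\Lambda\gtrsim1$. Adding these estimates proves the claim. ∎

### 7.2 Proof of Proposition 7.1

The weight satisfies
$$\partial_tw_N^2=-\tfrac23N\Lambda w_N^2\quad\text{and}\quad|\nabla w_N^2|\le\tfrac18\cdot\tfrac23N\Lambda w_N^2.$$
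By Proposition 7.4 and (7.3),
$$\frac{\mathrm d}{\mathrm dt}\int_{\mathbf T}w_N^2\mathfrak e\le\int_{\mathbf T}w_N^2\Big(\big(c-\tfrac13N\big)\Lambda\mathfrak e+\|P\varphi\|^2\Big).$$
Set $N_*:=3c$. For $N\ge N_*$ we obtain
$$\int_{\mathbf T}w_N^2\mathfrak e\le T\sup\|P\varphi\|_{0,N}^2.$$
Since $\|\nabla_z\varphi\|^2=\langle L\varphi,\varphi\rangle-\langle U\varphi,\varphi\rangle\lesssim\lambda^{-2}\mathfrak e$, this proves the case $k=0$, with $N_0=N_\lambda$.

Radial symmetry was not used. So for $k\ge1$ we may apply this case to $\partial_{x,z}^\alpha\varphi$ with $|\alpha|=k$, which again has zero Cauchy data.

The derivatives of $U+W$ of order at most $k$ are $\lesssim\lambda^{-k-3}$. Hence
$$\|[\partial^\alpha_{x,z},P]\varphi\|_{0,N+N_\lambda}\lesssim\|\varphi\|_{k-1,N+(k+4)N_\lambda}.$$
The right-hand side is controlled by the case $k-1$. The claim follows by induction, with $N_k:=N_{k-1}+(k+4)N_\lambda$. ∎

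## 8 Quadratic estimate

**Proposition 8.1.** *For each $k\ge m+8$ there is a constant $N_k'$ such that, for $N\ge1$ and $\varphi$ supported in $\{r\le5\}$,*
$$\|Q(\varphi)\|_{k,2N-N_k'}\lesssim\|\varphi\|_{k,N}^2+\|\varphi\|_{k,N}^3.$$

*Proof.* On a ball of radius a small multiple of $\sigma^{4/3}$, the weight $w_N$ varies by a bounded factor. Apply the Sobolev inequality on such balls. It loses a power of $\sigma$, which is absorbed by $w_1$. Since $k/2>(m+6)/2$, we obtain
$$w_{N-1}|\partial_{x,z}^\alpha\varphi|\lesssim\|\varphi\|_{k,N}\qquad\text{for }|\alpha|\le k/2. \tag{8.2}$$

In each term of a derivative of $Q(\varphi)$ of order at most $k$, all factors of $\varphi$ but one carry at most $k/2$ derivatives. The derivatives of the coefficients are $\lesssim\lambda^{-k-1}$. The estimate follows with $N_k':=(k+1)N_\lambda+1$. ∎

## 9 Conclusion of the proof of Theorem 1.3

**Proposition 9.1.** *There are $T>0$ and a smooth function $\varphi$ on $[0,T]\times\mathbf T\times\mathbf R^6$, radial in $z$ and with zero Cauchy data at $t=0$, such that*
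$$P\varphi+Q(\varphi)=-\chi(r/2)\,e. \tag{9.2}$$
*Every derivative of $\varphi$ is $\lesssim\lambda_0^p$ for every $p$.*

*Proof.* For $\delta>0$, (9.2) is a semilinear wave equation with smooth coefficients on $\{t\ge\delta\}$. Let $\varphi_\delta$ be its maximal solution with zero data at $t=\delta$. It is radial and supported in $\{r\le5\}$. It remains smooth as long as its $H^{k+1}\times H^k$–norm stays bounded, for $k=m+8$; see, e.g., [Sog08, Chapter I].

Because $e\in\mathcal S^{\infty,-4}$, every norm $\|\chi(r/2)e\|_{j,N}$ is bounded uniformly in $t$. Fix $N\ge\max\{N_*,1\}$ with $2N-N_k'\ge N+N_k+1$. Let $X$ be the left-hand side of the estimate in Proposition 7.1 for $\varphi_\delta$. Then Propositions 7.1 and 8.1 give
$$X\lesssim T^{1/2}(1+X^2+X^3).$$
By continuity there is a $T>0$, independent of $\delta$, such that $\varphi_\delta$ exists on $[\delta,T]$ and $X\le1$.

The same two propositions turn a bound with weight $N$ into a bound with weight $N+1$. So $\|\varphi_\delta\|_{k+1,N}$ is bounded for every $N$, uniformly in $\delta$. They also turn bounds of order $k+1$, for all weights, into bounds of order $k+2$. By induction, all the norms of $\varphi_\delta$ and $\partial_t\varphi_\delta$ are bounded uniformly in $\delta$.

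Using (8.2), and (9.2) for the higher time derivatives, every derivative of $\varphi_\delta$ is $\lesssim\lambda_0^p$ for every $p$. By Arzelà–Ascoli, a subsequence converges smoothly on $(0,T]$ as $\delta\to0$. The limit $\varphi$ obeys the same bounds, so it extends smoothly to $t=0$. Since $|\varphi_\delta|+|\partial_t\varphi_\delta|\lesssim t$, its Cauchy data vanish. ∎

The function
$$v:=V_\lambda+b+\varphi$$
solves (2.3) on $\{r<2\}$. It is smooth up to $t=0$, except on $\{0\}\times K\times\{z=0\}$. Indeed, at points of $\{0\}\times K$ with $z\neq0$, the functions $\lambda$ and $b$ vanish to infinite order and $V_\lambda$ is smooth.

**Cutting off.** Let $\mathsf d$ be the distance to $K\times\{0\}$ in $\mathbf R^m\times\mathbf R^6$, and regard $v$ as a solution on $\{\mathsf d<1\}$. Multiply its Cauchy data at $t=0$ by a smooth function, radial in $z$, that equals $1$ on $\{1/2\le\mathsf d\le3/4\}$ and is supported in $\{1/4<\mathsf d<1\}$.

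The resulting data are smooth and compactly supported. After shrinking $T$, they generate a smooth solution $\tilde v$ of (2.3) on $[0,T]$. By finite speed of propagation, $\tilde v=v$ near $\{\mathsf d=5/8\}$. We replace $v$ by $\tilde v$ on $\{\mathsf d\ge5/8\}$ and define $A$ by (2.2). It remains to verify the four assertions.

**(1)** On $\{\mathsf d\le5/8\}$, (2.4) and the bounds on $b$ and $\varphi$ give
$$|F_A|\lesssim\lambda^2\rho^{-4}+\lambda^{2-\kappa}\rho^{-3}. \tag{9.3}$$
Elsewhere $F_A$ is bounded. The upper bound follows because $\sigma\ge t$.

For $p\in K$ we have $\sigma(t,p)=t$ and $v(t,p,0)=2\lambda^{-2}+O(\Lambda^2)$. After shrinking $T$ once more, the lower bound follows from Proposition 4.1(1).

**(2)** Rescale $A$ about $(t,p)$ by the factor $\lambda(t,p)$. This multiplies $v$ by $\lambda(t,p)^2$ and dilates the variables. We have $\Lambda\lambda\to0$ as $t\to0$, and $b+\varphi\in\mathcal S^{2,-2}$. Hence the rescaled functions converge to $V_1$ in $C^\infty_{\rm loc}$.

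**(3)** The right-hand side of (9.3) has bounded norm in $L^2(\mathbf R^4)$, which proves the first claim. For $x\notin K$, the restriction of $F_A(t)$ to $\{x\}\times\mathbf R^4$ converges smoothly as $t\to0$. A porous set has measure zero, so $K$ has measure zero in $\mathbf R^m$. The second claim follows by dominated convergence in $x$.

**(4)** If $K_1=\{0\}$, then $\lambda$ and $b$ are even, and $\varphi$ has zero Cauchy data. So $\partial_tv=0$ at $t=0$ away from $K$. By (2.3), $v$ is even there. Hence $v(|t|,x,z)$ is a smooth solution on $[-T,T]$ away from $\{0\}\times K$.

Reversing time completes the proof of Theorem 1.3. ∎
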